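\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{problem}{Problem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bS}{\mathbf S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title[Harmonic manifolds of odd dimension]
{Harmonic manifolds of odd dimension and Damek--Ricci spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete simply connected harmonic manifolds of odd dimension.
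Up to scaling, they are the Euclidean spaces, the spheres, the real hyperbolic
spaces and the Damek--Ricci spaces. In particular, each of them is homogeneous
and is determined by its volume density. In odd dimensions this removes the
homogeneity hypothesis from the theorem of Heber (Geom Funct Anal 16:869--890
2006).
\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

A Riemannian manifold is called \textit{harmonic} if its volume density in
geodesic polar coordinates is a function $\theta$ of the radius alone. Flat
spaces and rank one symmetric spaces have this property. The Lichnerowicz
conjecture predicted that locally there are no others. It holds in dimension at
most four (see \cite{Bes78}) and, by Nikolayevsky \cite{Nik05}, in dimension
five. The compact simply connected case is due to Szab\'o.

\begin{theoremA}[\cite{Sza90}]
A compact simply connected harmonic manifold is a rank one symmetric space.
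\end{theoremA}

In the noncompact case Damek--Ricci \cite{DR92} found further examples, the
first of which has dimension seven.

\begin{example}\label{exa:1.1}
Let $\fv$ and $\fz$ be Euclidean spaces of dimensions $a,b\geq1$, and let
$J:\fz\to\mathfrak{so}(\fv)$ be linear. Define a Lie algebra
$\mathbb RA\oplus\fv\oplus\fz$, in which $\fv\oplus\fz$ is two-step nilpotent
and $\fz$ commutes with $\fv\oplus\fz$, by
\[
[A,U]=\tfrac12U,\quad [A,Z]=Z,\quad
\langle[U,U'],Z\rangle=\langle J_ZU,U'\rangle .
\]
Let $\bS_J$ be the simply connected group with the left invariant metric for
which the sum is orthogonal and $|A|=1$. If $J_Z^2=-|Z|^2I$ for all $Z$, then
$\bS_J$ is harmonic and is called a Damek--Ricci space.
\end{example}

Heber proved that no further example is homogeneous.

\begin{theoremB}[\cite{Heb06}]
A simply connected homogeneous harmonic manifold is flat, rank one symmetric,
or homothetic to a Damek--Ricci space.
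\end{theoremB}

Without homogeneity, the earlier rigidity theorems need other hypotheses.
Besson--Courtois--Gallot \cite{BCG95} and Knieper \cite{Kni12} assume a compact
quotient together with negative curvature, absence of focal points, or Gromov
hyperbolicity. Ramachandran--Ranjan \cite{RR96} prescribe the density of a
hyperbolic space, with a K\"ahler or quaternionic K\"ahler assumption in the
non-real cases. Itoh--Satoh \cite{IS18} study manifolds whose density is assumed
to be of hypergeometric type. The basic question is the following.

\begin{problem}
Classify the complete simply connected harmonic manifolds. Is every one of them
homogeneous?
\end{problem}

Our first main theorem answers it in every odd dimension.

\begin{theorem}\label{thm:1.1}
Let $M^n$ be a complete simply connected harmonic manifold of odd dimension
$n\geq3$. Then, up to scaling, $M^n$ is isometric to $\mathbb R^n$,
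$\mathbb S^n$, $\mathbb H^n$, or one of the Damek--Ricci spaces of
Example \ref{exa:1.1}.
\end{theorem}

\begin{remark}\label{rem:1.1}
No group action, compact quotient or curvature condition is assumed. In
particular, there are exactly four such manifolds in dimension seven, up to
scaling. The argument does not cover even dimensions. Parity enters through
Proposition \ref{pro:3.1}\,(3) and through the Euler class of $\mathbb S^{n-1}$.
\end{remark}

Ramachandran--Ranjan \cite{RR96} asked which harmonic manifolds are determined
by their density. Our second main theorem answers this in odd dimensions.

\begin{theorem}\label{thm:1.2}
Two complete simply connected harmonic manifolds of the same odd dimension
$n\geq3$ and with the same volume density are isometric.
\end{theorem}

The central step resembles an argument of Luo--Xing \cite[Section 4.4]{LX26}.
They differentiate the Gauss equation of a Legendrian submanifold twice and
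recognize a Gram endomorphism in the result. Its positivity gives a pointwise
obstruction that needs no compactness. We work with the determinant
identity satisfied by the Jacobi fields of a harmonic manifold. Its second
variation is a Gram kernel up to terms that a differential operator removes
(Lemma \ref{lem:4.3}). Positivity then excludes all deformations of the Jacobi
operator except two, and forces those two to be orthogonal.

We borrow three ideas. The continuation of Jacobi fields into the
Siegel half-space, and the resulting curvature bound, come from Lempert--Sz\H oke
\cite{LS91}. Lemma \ref{lem:4.1} adapts Mok's proof that holomorphic isometries
are algebraic \cite{Mok12}. Proposition \ref{pro:4.1} is a noncompact analogue
of Szab\'o's determination of the density \cite{Sza90}.

Section \ref{sect:2} fixes notation and recalls the facts that we use.
Section \ref{sect:3} contains the curvature computations for
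Example \ref{exa:1.1}. In Section \ref{sect:4} we determine the density, prove
the Gram identity, and classify the limits of $M^n$ along rays. The two main
theorems are proved in Section \ref{sect:5}.

\section{Preliminaries}\label{sect:2}

Until Section \ref{sect:5.1}, $M^n$ is a complete, simply connected, noncompact
and non-flat harmonic manifold, and $m=n-1$. The Jacobi operator of $w$ is
$R_w=R(\cdot,w)w$. For matrices we put $\langle B,C\rangle=\tr(B^TC)$.

\subsection{Harmonic manifolds}\label{sect:2.1}~

We use the following facts; see \cite[Chapter 6]{Bes78} and \cite{Kni12}. The
metric is Einstein and real analytic, and there are no conjugate points. By
Ledger's formulas,
\begin{equation}\label{eqn:2.1}
\tr R_w\ \text{ and }\ \tr R_w^2\ \text{ are constant on the unit tangent bundle.}
\end{equation}
Busemann functions are analytic \cite{RS03}. The density $\theta$ is an
exponential polynomial \cite{Nik05}, and $\theta(-t)=(-1)^m\theta(t)$.

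By \eqref{eqn:2.1} the curvature is bounded in terms of $\theta$. The injectivity
radius is infinite and the metric is Einstein, so all $\nabla^jR$ are bounded
too. Let $\mathcal U$ be the space of isometry classes of pairs $(M',w)$, where
$M'$ is as above with the given density and $w$ is a unit vector. It is compact
in the smooth Cheeger--Gromov topology, and the geodesic flow acts continuously
on it. By analyticity, $(M',w)$ is determined by the tensors $\nabla^jR$ at the
foot point of $w$.

\subsection{Jacobi tensors}\label{sect:2.2}~

Along a unit speed geodesic, a symplectic basis of the normal Jacobi fields is a
pair of Lagrange tensors $Y,\tilde Y$ with Wronskian $I$. Where $Y$ is invertible,
$\Sigma=Y^{-1}\tilde Y$ is symmetric and $\Sigma'=(Y^TY)^{-1}$. The Jacobi tensor
with value $0$ and derivative $I$ at $t'$ is $Y(t)(\Sigma(t)-\Sigma(t'))Y(t')^T$.
Hence
\begin{equation}\label{eqn:2.2}
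\det\bigl(\Sigma(t)-\Sigma(t')\bigr)=\frac{\theta(t-t')}{\det Y(t)\det Y(t')}.
\end{equation}
A change of basis acts on $\Sigma$ by a symplectic fractional linear
transformation. The curve $\Sigma$ determines the Jacobi operator up to a
constant rotation.

Fix $o\in M^n$ and a unit vector $v\in T_oM^n$. We write $\Phi_v$ for the curve
$\Sigma$ defined by $Y(0)=0$, $Y'(0)=I$, $\tilde Y(0)=-I$, $\tilde Y'(0)=0$. Then
$\det Y=\theta$, the metric in polar coordinates is $dt^2+(\Phi_v')^{-1}$, and
\begin{equation}\label{eqn:2.3}
\Phi_v(t)=-t^{-1}I+\tfrac t3R_v+O(t^2).
\end{equation}

\section{Damek--Ricci spaces}\label{sect:3}

Let $\{e_i\}$ and $\{Z_\alpha\}$ be orthonormal bases of $\fv$ and $\fz$, and put
$J_\alpha=J_{Z_\alpha}$. In exponential coordinates $s=(V,Z)$ on the nilpotent
group, the left invariant fields are
$X_i=\partial_{e_i}+\frac12\partial_{[V,e_i]}$ and $\partial_\alpha$. The space
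$\bS_J$ has coordinates $(t,s)$ and the orthonormal frame
\begin{equation}\label{eqn:3.1}
A=\partial_t,\quad x^{1/2}X_i,\quad x\,\partial_\alpha,\qquad x:=e^t.
\end{equation}
The \textit{degree} of a polynomial is counted with weight $1$ on $\fv$ and
weight $2$ on $\fz$.

For arbitrary $J$, the Koszul formula shows that $\mathbb RA\oplus\fz$ is tangent
to a totally geodesic submanifold of curvature $-1$. For $|Z|=1$ and $U\in\fv$ it
also gives
\begin{equation}\label{eqn:3.2}
R_AU=-\tfrac14U,\qquad
\langle R_ZU,U\rangle=-\tfrac12|U|^2+\tfrac14|J_ZU|^2 .
\end{equation}
Moreover, for $U,U'\in\fv$, the expansion of $\sec+1$ at the plane
$(A+U)\wedge(Z+U')$ begins with
\begin{equation}\label{eqn:3.3}
\langle(R_Z+1)U,U\rangle+\langle(R_A+1)U',U'\rangle
\pm\tfrac32\langle J_ZU,U'\rangle,
\end{equation}
with a fixed sign that will not matter.

Now let $\bS=\bS_J$ be a Damek--Ricci space. For $V\neq0$ and $Z\neq0$, the
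vectors $A,V,J_ZV,Z$ are tangent to a totally geodesic complex hyperbolic plane.
The complex lines of these planes and their left translates will be called
\textit{complex lines} of $\bS$. They are totally geodesic of curvature $-1$. Put
\begin{equation}\label{eqn:3.4}
E_V=V\otimes V+\sum_\alpha J_\alpha V\otimes J_\alpha V,\qquad
D(V,Z)=[J_Z,E_V].
\end{equation}
For $|V|=1$, the operator $E_V$ is an orthogonal projection. Let $\mathcal S_Z$
be the space of symmetric endomorphisms of $\fv$ that anticommute with $J_Z$.

\begin{proposition}\label{pro:3.1}
A Damek--Ricci space has the following properties.
\begin{enumerate}
\item[(1)] For a unit vector $w\in\mathbb RA\oplus\fv$, the eigenvalues of $R_w$
on $w^\perp$ are $-\frac14$ and $-1$, with multiplicities $a$ and $b$. The tangent
planes of complex lines are exactly the planes spanned by such a $w$ and a
$(-1)$-eigenvector of $R_w$.
\item[(2)] Let $w$ be the unit vector near $A$ with components $\varepsilon V$
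and $\varepsilon^2Z$. After a rotation that tends to $I$, the operator $R_w$ is
block diagonal with $\fv$-block
$-\frac14I+\frac34\varepsilon^4D(V,Z)+O(\varepsilon^5)$.
\item[(3)] Let $b$ be even and $|Z|=1$. There is a self-adjoint operator $D_Z$
on symmetric endomorphisms with $D(V,Z)=D_Z(V\otimes V)$. It vanishes on
$\mathcal S_Z^\perp$, maps $\mathcal S_Z$ bijectively onto itself, and satisfies
$D_Z(J_ZB)=-J_ZD_Z(B)$ there.
\item[(4)] Along every geodesic, either $\gamma'\equiv A$ or $\gamma'\to-A$ as
$t\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=cA+V+Z$ be a unit vector. The span of $A,V,J_ZV,Z$ is invariant under
$R_w$, and there $R_w$ is the Jacobi operator of the complex hyperbolic plane. By
\cite[Section 4.1]{BTV95}, on the orthogonal complement $R_w$ has the diagonal
blocks
\[
-\tfrac14I-\tfrac34\sum_{Z_\alpha\perp Z}J_\alpha V\otimes J_\alpha V,\qquad
-(1-\tfrac34|V|^2)I,
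\]
and the off-diagonal block $Z'\mapsto\frac34(J_{Z'}J_ZV-cJ_{Z'}V)$. Letting
$Z\to0$ gives the eigenvalues in (1). The $(-1)$-eigenvectors are the vectors
$cZ'+J_{Z'}V$, and each complex line is tangent to some vector with zero
$\fz$-component. This proves (1).

Since $c^2=1-|V|^2-|Z|^2$, the Schur complement of $R_w+\frac14$ is
\[
\tfrac34\sum_{Z_\alpha\perp Z}
\bigl(J_ZJ_\alpha V\otimes J_\alpha V+J_\alpha V\otimes J_ZJ_\alpha V\bigr)
=\tfrac34D(V,Z)
\]
up to terms of degree at least six. This proves (2).

For (3), put $C(B)=\sum_{Z_\alpha\perp Z}J_\alpha BJ_\alpha^T$ and
$D_Z(B)=[J_Z,C(B)]$. This is zero if $B$ commutes with $J_Z$, and it equals
$2J_ZC(B)$ on $\mathcal S_Z$. The operator $C$ is self-adjoint and anticommutes
with multiplication by $J_Z$. It is a sum of $b-1$ commuting involutions, so it is
invertible when $b$ is even.

Finally, the geodesic equation gives $c'=-\frac12|V|^2-|Z|^2$ for
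$\gamma'=cA+V+Z$, and (4) follows.
\end{proof}

\section{Harmonic manifolds and their limits along rays}\label{sect:4}

\subsection{The volume density}\label{sect:4.1}~

Let $\mathcal R$ be the algebra of entire functions generated by the translates
of $\theta$. It has countable dimension. Let $\mathfrak S$ be the Siegel
half-space of complex symmetric matrices with positive definite imaginary part.

\begin{lemma}\label{lem:4.1}
Near any $v_0$, each entry of $\Phi_v(t)$ is a root of a nonzero polynomial whose
coefficients are finite sums $\sum c_i(v)f_i(t)$, with $c_i$ analytic and
$f_i\in\mathcal R$.
\end{lemma}

\begin{proof}
Fix $v$ and let $\mathcal W$ be the Zariski closure of $\Phi_v((0,\infty))$. It is
irreducible and invariant under conjugation. It meets $\mathfrak S$, because
$\Phi_v'>0$. Choose finitely many $t_j$ such that the polynomials
$\pi_j=\det(\,\cdot-\Phi_v(t_j))$ span all the polynomials
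$\det(\,\cdot-\Phi_v(t))$, and put $\pi=(\pi_j)$. We claim that
\begin{equation}\label{eqn:4.1}
\pi\ \text{ is injective on }\ \mathcal W\cap\mathfrak S .
\end{equation}
If $\pi(B)=\pi(B')$, then $\det(B-C)=\det(B'-C)$ for all $C\in\mathcal W$. Taking
$C=\bar B$ and $C=\bar B'$, we get
\[
|\det(B-\bar B')|^2=|\det(B-\bar B)|\,|\det(B'-\bar B')|.
\]
This is equality in the Cauchy--Schwarz inequality for the Gaussians
$e^{\mathrm i\xi^TB\xi/2}$ and $e^{\mathrm i\xi^TB'\xi/2}$ in $L^2(\mathbb R^m)$.
Hence $B=B'$.

Thus $\pi$ is generically finite on $\mathcal W$. By \eqref{eqn:2.2}, each
$\pi_j\circ\Phi_v$ is a quotient of elements of $\mathcal R$. So each entry
$\sigma$ of $\Phi_v$ is algebraic over $\mathcal R$.

By Baire's theorem, some finite set of products $f_i\sigma^k$, with the $f_i$
taken from a basis of $\mathcal R$, is linearly dependent for all $v$ in an open
set. Its Wronskian in $t$ is analytic in $v$, so it is dependent for all $v$ near
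$v_0$. For a minimal such set, Cramer's rule gives a relation with coefficients
analytic in $v$.
\end{proof}

Let $\ell\in(0,\infty]$ be the least $y>0$ with $\theta(\mathrm iy)=0$.

\begin{lemma}\label{lem:4.2}
Each $\Phi_v$ extends to a holomorphic map from the strip $0<\im t<\ell/2$ to
$\mathfrak S$. Moreover, $\ell<\infty$ and $\sec\geq-(\pi/\ell)^2$, and $\theta$
has no zero with $0<\im t<\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:4.1} and its proof, $\Phi_v$ continues along all paths that
avoid a discrete set. By \eqref{eqn:2.2}, every continuation satisfies
\[
\det(2\mathrm i\im\Phi_v(t))=\theta(2\mathrm i\im t)/|\theta(t)|^2 .
\]
Hence it remains in $\mathfrak S$ as long as the path remains in the strip. It is
single valued there by \eqref{eqn:4.1}. The isolated singularities are removable,
since $\mathfrak S$ is biholomorphic to a bounded convex domain. If $t$ and
$\bar t'$ lie in the strip, then $\Phi_v(t)-\Phi_v(t')\in\mathfrak S$ is
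invertible. This gives the statement about zeros.

Put $c=\pi/\ell$ and let $\xi$ be a real unit vector. The function
$\xi^T\Phi_v\xi$ is a Herglotz function of $e^{2ct}$, or of $t$ if $c=0$. Adding
$c\coth ct$, or $1/t$, removes the atom at $t=0$ from its representing measure.
The sum is again a Herglotz function, so its derivative at $0$ is nonnegative. By
\eqref{eqn:2.3} this means $R_v\geq-c^2$. If $c=0$, then $\sec\geq0$. Myers'
theorem gives $\operatorname{Ric}\leq0$, and $M^n$ would be flat.
\end{proof}

From now on we scale the metric so that $\ell=\pi$.

\begin{proposition}\label{pro:4.1}
One has $\sec\geq-1$ and
\begin{equation}\label{eqn:4.2}
\theta(t)=2^m\sinh^m(t/2)\cosh^b(t/2)
\end{equation}
for an integer $b$ with $1\leq b\leq m$.
\end{proposition}

\begin{proof}
Let $r$ be a zero of $\theta$ of order $k$ with $\im r=\pi$. We show that
\begin{equation}\label{eqn:4.3}
\theta(r+t)=(-1)^k\theta(r-t).
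\end{equation}
Put $t_1=x_1+\mathrm i\pi/2$ and $t_2=x_2-\mathrm i\pi/2$, with $x_1,x_2>0$ and
$t_1-t_2=r$. Let $\Gamma$ be the polygonal path through $t_2,x_2,x_1,t_1$. In
Lemma \ref{lem:4.1} we may take square-free polynomials. For generic $v_0$ and
$x_1$, their leading coefficients, their discriminants and $\theta$ do not vanish
on $\Gamma$. Then $\Phi_v(t)$ is holomorphic for complex $v$ near $v_0$ and $t$
near $\Gamma$. Since $\det\Phi_v'=\theta^{-2}$, the expression
$dt^2+(\Phi_v')^{-1}$ is a holomorphic Riemannian metric there. All geodesics
close to the curve $v=v_0$ continue along $\Gamma$.

Consider one such geodesic that is real, with its own curve $\Phi$, and put
$C(t)=\Phi(t)-\Phi(t_2)$. By Lemma \ref{lem:4.2}, $\im C(t_1)\geq0$, and
$\im C(t)>0$ just below $t_1$. Hence $\ker C(t_1)$ is spanned by real vectors. For
a real vector $\xi\neq0$ in this kernel, the Hopf lemma applied to
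$\im\xi^TC\xi$ gives $\re\xi^TC'(t_1)\xi<0$. So $C'(t_1)$ is nondegenerate on the
kernel, and the order of $\det C$ at $t_1$ equals $\dim\ker C(t_1)$. Thus $t_2$ and
$t_1$ are conjugate with multiplicity exactly $k$, and $k\leq m$. Real geodesics
form a uniqueness set for holomorphic functions. Therefore this multiplicity, and
the density $\theta$, persist for all nearby complex geodesics.

Let $p=(v_0,t_2)$ and $q=(v_0,t_1)$. The map $w\mapsto\exp_p(rw)$ has constant rank
$m-k$ on an open set of unit vectors. Its image is a submanifold $F$ through $q$,
which these geodesics meet orthogonally. Since the order $k$ equals the
multiplicity, the normal space $N_qF$ is complementary to $T_qF$. So it is
nondegenerate, of dimension $k+1\geq2$. By counting dimensions, the tangent
vectors of the geodesics fill an open subset of the unit normal bundle.

Let $\Theta$ be the Jacobian of the normal exponential map on $N_qF$, so that
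$\Theta(0)=1$. The Jacobi fields that vanish at $p$ are the $F$-Jacobi fields.
Therefore
\[
\Theta(t\nu)=\mathrm{const}\cdot t^{-k}\theta(r+t)
\]
for $\nu$ in an open subset of the quadric $\langle\nu,\nu\rangle=1$, with a
constant independent of $\nu$. The quadric is connected, so each homogeneous term
of $\Theta$ is constant on all of it. Comparing $\nu$ with $-\nu$ shows that the
odd terms vanish. This is \eqref{eqn:4.3}.

It follows that $\theta(t+2r)=\pm\theta(t)$, and in particular
$\theta(t+2\pi\mathrm i)=\pm\theta(t)$. Hence $\theta(2\re r)=0$, which forces
$\re r=0$. With Lemma \ref{lem:4.2}, the zeros of $\theta$ are now known. They are
$2\pi\mathrm i\mathbb Z$, of order $m$, and $\pi\mathrm i+2\pi\mathrm i\mathbb Z$,
of some order $b$. The quotient of the two sides of \eqref{eqn:4.2} is entire,
even, zero-free and of exponential type. Hence it is $1$.
\end{proof}

Put $a=m-b$ and $x=e^t$. Then \eqref{eqn:2.2} takes the form
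\begin{equation}\label{eqn:4.4}
\det\bigl(\Sigma(x)-\Sigma(y)\bigr)=(x-y)^a(x^2-y^2)^b\,c(x)c(y),
\end{equation}
and in Lemma \ref{lem:4.1} we may replace $\mathcal R$ by $\mathbb C[x]$.

\subsection{The Gram identity}\label{sect:4.2}~

Let $\mathcal E$ be the span of the functions $x^\mu(\log x)^k$ with
$\mu\in\mathbb C$ and $k\geq0$. Let $\mathcal L\subset\mathcal E$ be the Laurent
polynomials. A \textit{family} is a formal solution
$\Sigma=\Sigma_0+\varepsilon\Sigma_1+\cdots$ of \eqref{eqn:4.4} whose coefficients
are real symmetric matrices with entries in $\mathcal E$, where
\[
\Sigma_0=\diag(xI_a,x^2I_b),\qquad
\Sigma_j=\begin{pmatrix}P&Q\\Q^T&S\end{pmatrix}.
\]
Constant factors in the blocks of $\Sigma_0$ are immaterial. The \textit{weight}
of $x^k$ is $k-1$ in $P$, $k-\frac32$ in $Q$, and $k-2$ in $S$. Symplectic changes
of basis add to $\Sigma_j$ exactly the terms
\[
1,x,x^2\ \text{ in }P,\qquad 1,x,x^2,x^3\ \text{ in }Q,\qquad
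1,x^2,x^4\ \text{ in }S.
\]
We call these terms \textit{trivial}. They can be removed order by order.

\begin{lemma}\label{lem:4.3}
For every family the following hold.
\begin{enumerate}
\item[(1)] All entries of all $\Sigma_j$ are Laurent polynomials.
\item[(2)] Modulo trivial terms, the first nonzero $\Sigma_j$ with $j\geq1$ has
\[
P=x^{-1}p_++x^3p_-,\quad Q=S=0,\qquad
\tr p_\pm=0,\quad\langle p_+,p_-\rangle=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta f=f(x)-f(y)$ and $E=(\delta\Sigma_0)^{-1}\delta\Sigma-I$. By
\eqref{eqn:4.4}, $\tr\log(I+E)$ has the form $f(x)+f(y)$. The operator
$\partial_x^3\partial_y^3\circ(x^2-y^2)$ annihilates such functions. It also
annihilates $\tr E$. Hence
\begin{equation}\label{eqn:4.5}
\partial_x^3\partial_y^3\Bigl((x^2-y^2)\sum_{k\geq2}\tfrac{(-1)^k}{k}\tr E^k\Bigr)=0.
\end{equation}
The contribution of $\Sigma_j$ to $(x^2-y^2)\tr E^2$ at order $2j$ is
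\begin{equation}\label{eqn:4.6}
F=\frac{x+y}{x-y}|\delta P|^2+\frac{2}{x-y}|\delta Q|^2+\frac{|\delta S|^2}{x^2-y^2}.
\end{equation}

(1) Write $\mathcal E=\mathcal L\oplus\mathcal E'$, where $\mathcal E'$ is the
$\mathcal L$-module spanned by the remaining monomials. Suppose that $\Sigma_j$ is
the first coefficient with a nonzero $\mathcal E'$-part $(P',Q',S')$. Take the
coefficient of $\varepsilon^{2j}$ in the bracket of \eqref{eqn:4.5} and clear
denominators. The result lies in $\mathcal E\otimes\mathcal E$. By \eqref{eqn:4.5}
it has no component in $\mathcal E'\otimes\mathcal E'$. Only the mixed terms of
\eqref{eqn:4.6} can contribute to that component, so
\[
(x+y)^2\langle P'(x),P'(y)\rangle+2(x+y)\langle Q'(x),Q'(y)\rangle
+\langle S'(x),S'(y)\rangle=0.
\]
At $y=x>0$ this is a sum of squares. Hence $P',Q',S'$ vanish, a contradiction.

(2) Remove the trivial terms of $\Sigma_j$. Now $\partial_x^3\partial_y^3F=0$. In
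particular, $F$ has no pole along $x+y=0$, so $S$ is even. Then $F$ is a Laurent
polynomial, and it contains no monomial $x^ky^l$ with $k,l\notin\{0,1,2\}$.

Suppose that the largest weight $\mu$ in $\Sigma_j$ exceeds $2$, and consider the
top homogeneous part of $F$, which has degree $2\mu+2$. If $\mu\notin\mathbb Z$,
the top term is $Q=qx^{\mu+3/2}$, and the coefficient of $x^{2\mu-1}y^3$ is
$2|q|^2$. If $\mu\in\mathbb Z$, the top terms are $P=px^{\mu+1}$ and
$S=s'x^{\mu+2}$. The coefficient of $x^{2\mu-1}y^3$ is then $2|p|^2$. Once $p=0$,
the coefficient of $x^{2\mu-2}y^4$ is $|s'|^2$, where $\mu\geq4$ is even unless
$s'=0$. So all top terms vanish, a contradiction.

The family $\Sigma(1/x)^{-1}$ has the opposite weights, so no weight is less than
$-2$. This leaves $P=x^{-1}p_++x^3p_-$. The coefficient of $x^3y^{-1}$ in $F$ is
$-2\langle p_+,p_-\rangle$. Finally, at order $j$ the function $\tr E$ has the form
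$f(x)+f(y)$, which gives $\tr p_\pm=0$.
\end{proof}

We shall also use families in several parameters, together with the polarized
form of the last computation. Consider the cross term in \eqref{eqn:4.6} between
$P=x^3p_-$ and another coefficient whose first block is $\sum P_lx^l$. For $l<0$ it
contains $x^3y^l$ with coefficient $-2\langle p_-,P_l\rangle$. If this cross term
is the only contribution to \eqref{eqn:4.5} at some order, then
\begin{equation}\label{eqn:4.7}
\langle p_-,P_l\rangle=0,\qquad l<0 .
\end{equation}

Families arise as follows. Let $dt^2+g_t$ be a metric satisfying \eqref{eqn:4.4}
in coordinates $(t,s)$. Regard $h=g_t^{-1}$ as a quadratic form in a covector
$\eta$. Suppose that its Taylor coefficients in $s$ lie in $\mathcal E$ and that
$h=\diag(xI_a,x^2I_b)$ at $s=0$. Solve the Hamilton--Jacobi equation
\begin{equation}\label{eqn:4.8}
\partial_tW=\sqrt{1-h(d_sW)}-1,\qquad W=\langle s,\eta\rangle+W_2+W_3+\cdots,
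\end{equation}
where $W_k$ is homogeneous of order $k$ in $\eta$, by taking primitives term by
term. The geodesics near the axis $s=0$ are given by $W_\eta=s_0$, and
$(s_0,\eta)$ are Darboux coordinates on the space of geodesics. The Jacobi fields
that vanish at a given point form the graph of $W_{\eta\eta}$. Thus
$\Sigma=-W_{\eta\eta}$, taken along the geodesic as a function of the arc length
$t+O(|\eta|^2)$, is a family in the parameters $(s_0,\eta)$. For $\eta=0$ it is
$\int h\,dt$.

\subsection{Limits along rays}\label{sect:4.3}~

\begin{proposition}\label{pro:4.2}
Let $\gamma$ be a geodesic. There is an integer $N$ such that, in a parallel frame
along $\gamma$, every component of every $\nabla^jR$ is a convergent power series
in $e^{-t/N}$ for large $t$. The eigenvalues of $R_{\gamma'(t)}$ tend to
$-\frac14$ and $-1$, with multiplicities $a$ and $b$.
\end{proposition}

\begin{proof}
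Put $v_0=\gamma'(0)$. Restrict an entry of $\Phi_v$ to a generic coordinate line
through $v_0$. By Lemma \ref{lem:4.1}, its Taylor series is a root of a nonzero
polynomial over $\mathbb C[[\varepsilon]][x]$, of degree at most some $d$ that
does not depend on the line. Distinct $\mathbb C(x)$-embeddings of the field
generated by the Taylor coefficients give distinct roots. So this field is
algebraic of degree at most $d$ over $\mathbb C(x)$. Consequently, in polar
coordinates the components of all $\nabla^jR$ along $\gamma$ are Puiseux series in
$1/x$ with a common denominator.

The curve $\Phi=\Phi_{v_0}$ increases on $(0,\infty)$. It is bounded above there
because there are no conjugate points. Put $\Sigma=(\Phi(\infty)-\Phi)^{-1}$. This
corresponds to taking for $Y$ the stable Jacobi tensor. For a real vector
$\xi\neq0$ we have $\xi^T\Sigma\xi\sim\mathrm{const}\cdot x^{2\mu(\xi)}$. Here
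$\mu>0$ because $\Sigma\to\infty$, and $\mu\leq1$ because $\sec\geq-1$ gives
$|Y^{-1}|=O(e^t)$.

Choose a basis adapted to the filtration by $\mu$, and let $L$ be the diagonal
matrix of exponents. Then $x^{-L}\Sigma x^{-L}$ has a limit $C\geq0$, which is
definite on each eigenspace of $L$. Monotonicity of $\Sigma$ gives $LC+CL\geq0$.
Hence $\ker C$ is $L$-invariant, and so it is zero. Change the basis so that
$C=I$, and put $G(\rho)=\rho^L(\rho^L)^T$. In the limit, \eqref{eqn:4.4} becomes
$\det(I-G(\rho))=(1-\rho)^a(1-\rho^2)^b$ for $0<\rho<1$. Thus, for small $\rho$,
\begin{equation}\label{eqn:4.9}
\sum_{k\geq1}\tfrac1k\tr G^k=a\rho+(\tfrac a2+b)\rho^2+O(\rho^3).
\end{equation}

If $a=0$, the lowest term shows that $L=I$. Otherwise the least eigenvalue of $L$
is $\frac12$, and its eigenprojection $\Pi$ satisfies $\tr\Pi\Pi^T=a$. All exponents
in $\tr G$ are at most $2$, and $\tr G(1)=m$. So \eqref{eqn:4.9} forces
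$\tr G=a\rho+b\rho^2$, and then $\tr(\Pi\Pi^T)^2=a$. The nonzero eigenvalues of
$\Pi\Pi^T$ are at least $1$. Hence $\Pi$ is an orthogonal projection of rank $a$.
Comparing degrees in $\rho$ gives $\tr L=\frac a2+b$. Therefore $L=I-\frac12\Pi$.

Now $(Y^TY)^{-1}=x^L(2L+o(1))x^L$ and $Y^TY'=\frac12(Y^TY)'$. So the frame $Yx^L$
has a Gram matrix with a definite limit, and its connection matrix is a Puiseux
series that tends to $0$. A parallel frame therefore differs from it by a
convergent Puiseux series. In that frame $R_{\gamma'}\to-L^2$. The components of
$\nabla^jR$ are bounded, so they contain no positive powers of $x$.
\end{proof}

It follows from \eqref{eqn:2.1} that
\begin{equation}\label{eqn:4.10}
\tr R_w=-\tfrac a4-b,\qquad \tr R_w^2=\tfrac a{16}+b,\qquad |w|=1.
\end{equation}
Moreover, $(M^n,\gamma'(t))$ converges in $\mathcal U$ as $t\to\infty$. In the
limit manifold, all $\nabla^jR$ are parallel along the marked geodesic. By
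analyticity, parallel transport along it is then induced by a one-parameter group
of isometries. We call such a geodesic an \textit{axis}, and these isometries
\textit{transvections}.

\subsection{Manifolds with an axis}\label{sect:4.4}~

\begin{proposition}\label{pro:4.3}
Let $n$ be odd and $a>0$, and suppose that $M^n$ has an axis $\gamma$. Then $b$ is
even, and $(M^n,\gamma'(0))$ is isometric to $(\bS,A)$ or $(\bS,-A)$ for a
Damek--Ricci space $\bS$ with the dimensions $a,b$. These two pairs are not
isometric to each other.
\end{proposition}

\begin{proof}
\textit{Step 1: coordinates.} Using the Busemann function of $\gamma$, write the
metric as $dt^2+g_t$ with $\gamma=\{s=0\}$. Let $\fv$ and $\fz$ be the eigenspaces
of $R_{\gamma'}$ for $-\frac14$ and $-1$. The transvections act on the space of
$t$-lines with linear part $\diag(e^{\tau/2}I,e^\tau I)$. In formal
Poincar\'e--Dulac coordinates they are
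\[
(V,Z)\longmapsto\bigl(e^{\tau/2}V,\;e^\tau(Z+\tau\beta(V))\bigr)
\]
with $\beta$ quadratic. Hence $h=g_t^{-1}$ has Taylor coefficients in
$\mathcal E$, and its $\fv\fz$-block contains the term $te^t\,d\beta(V)$. By Lemma
\ref{lem:4.3}\,(1), $\beta=0$, and
\[
h=x^2h_2+xh_1+\sum_{j\geq1}x^{-j}h_{-j}.
\]
The three blocks of $h_j$ are homogeneous polynomials in $s$, of degrees $2-2j$,
$3-2j$ and $4-2j$.

Thus $h_2=\sum\partial_\alpha^2$. Completing the square in $h_1$ gives
$\sum X_i^2$ plus a $\fz\fz$-term of degree two. That term is not trivial, so it
vanishes by Lemma \ref{lem:4.3}\,(2). After adding a quadratic function of $V$ to
$Z$, the $X_i$ are the fields of \eqref{eqn:3.1} for some linear map $J$. Put
$\xi_i=\eta(X_i)$ and $\lambda_\alpha=\eta(\partial_\alpha)$. Then
$h_2=|\lambda|^2$, $h_1=|\xi|^2$, and
\begin{equation}\label{eqn:4.11}
h_{-1}=p(\xi,\xi)+2q(\xi,\lambda)+\cdots,\qquad h_{-2}=p'(\xi,\xi)+\cdots,
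\end{equation}
where $p,q,p'$ have degrees $4,5,6$ in $s$. By Lemma \ref{lem:4.3}\,(2),
$\tr p=0$. The same lemma shows that if $p$ vanishes on $\{V=0\}$, on $\{Z=0\}$, or
everywhere, then so do all $h_{-j}$. In particular,
\begin{equation}\label{eqn:4.12}
p=0\quad\Longrightarrow\quad (M^n,\gamma'(0))\cong(\bS_J,A).
\end{equation}

\smallskip
\textit{Step 2: the Clifford relations.} The only term of the $h_{-j}$ that affects
the curvature on $\gamma$ is the part $p^0$ of $p$ that is quadratic in $Z$. It adds
a nonzero multiple of $p^0(Z)$ to $R_Z|_\fv$, and it changes no component of another
type.

For $|Z|=1$, the operator $R_Z$ has the eigenvalue $-1$ on a $b$-dimensional
subspace of $\mathbb RA\oplus\fz$. By \eqref{eqn:4.10} and the Cauchy--Schwarz
inequality, $R_Z|_\fv=-\frac14I$. Taking the trace in \eqref{eqn:3.2} gives
$\tr J_Z^TJ_Z=a$. Since $\sec\geq-1$, the form \eqref{eqn:3.3} is nonnegative, so
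$J_Z$ has operator norm at most $1$. Hence $J_Z^2=-I$ and $p^0=0$.

Thus $\bS=\bS_J$ is a Damek--Ricci space, and $M^n$ has the curvature tensor of
$\bS$ along $\gamma$. In particular, $a$ is even. Since $m$ is even, so is $b$.

\smallskip
\textit{Step 3: two orthogonal subspaces.} Consider the family given by
\eqref{eqn:4.8}. Its coefficient of degree $i$ in $s_0$ and degree $j$ in $\eta$
has weight $(j-i)/2$. Remove all trivial terms, using the frame
$X_i,\partial_\alpha$ when $\eta=0$. By Lemma \ref{lem:4.3}, no term of total degree
$1$, $2$ or $3$ remains. The term of total degree $4$ is
\[
P=-x^{-1}p(s_0)+x^3p_-(\eta),\qquad\langle p(s_0),p_-(\eta)\rangle=0 .
\]
In total degree $5$, only the bidegrees $(5,0)$ and $(0,5)$ remain. In bidegree
$(2,4)$ the $P$-block is trivial. Hence the only contribution to \eqref{eqn:4.5} in
bidegree $(6,4)$ is the cross term of $p'$ and $p_-$. By \eqref{eqn:4.7},
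$\langle p'(s_0),p_-(\eta)\rangle=0$.

Let $\Pi$ be the orthogonal projection onto the span of all values of $p$ and
$p'$. We have shown that $\Pi p_-=0$.

From $\Sigma'=(Y^TY)^{-1}$ and $R=-Y''Y^{-1}$ one finds that the term of degree $4$
changes the $\fv$-block of the Jacobi operator by
$3x^{-2}p(s_0)+3x^2p_-(\eta)$. The geodesic through $\gamma(0)$ with
$\eta=(V,Z)$ has $s_0=(-V,-Z/2)$ to leading degree. Comparing with Proposition
\ref{pro:3.1}\,(2) at $x=1$, we obtain
\begin{equation}\label{eqn:4.13}
D(V,Z)=4p(-V,-Z/2)+4p_-(V,Z).
\end{equation}
Put $D^+=\Pi D$ and $D^-=D-D^+$. Then $p=-\frac12D^+$. In particular, $p$ is
quadratic in $V$ and linear in $Z$. Up to constants, $D^\pm$ are the coefficients of
$e^{\mp2t}$ in the Jacobi operators of the geodesics through $\gamma(0)$. They are
therefore interchanged when $\gamma$ is reversed.

By Step 1, all $h_{-j}$ vanish on $\{V=0\}$ and on $\{Z=0\}$. Apply Lemma
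\ref{lem:4.3}\,(2) with $\eta=0$ and $s_0=(\varepsilon^3V,\varepsilon Z)$. The part of
$q$ that is linear in $V$ would be the leading term, so it vanishes. Hence $q$ is
cubic in $V$ and linear in $Z$. We regard it as a vector $q(Z,\lambda)\in\fv$ that
depends on $V$.

\smallskip
\textit{Step 4: absence of logarithms.} By \eqref{eqn:4.8},
$W_2=-\frac12\int h\,dt$ and $\partial_tW_3=-h(\eta,d_sW_2)$. A term of
$\partial_tW_3$ independent of $t$ would produce a logarithm in $\Sigma$ at first
order in $\eta$. By Lemma \ref{lem:4.3}\,(1) there is none. In terms of Poisson
brackets, this says $\{h_1,h_{-1}\}+\frac12\{h_2,h_{-2}\}=0$, that is,
\begin{equation}\label{eqn:4.14}
\Bigl(\sum_i\xi_iX_i+\langle J_\lambda\xi,\partial_\xi\rangle\Bigr)h_{-1}
+\tfrac12\sum_\alpha\lambda_\alpha\partial_\alpha h_{-2}=0 .
\end{equation}
Below, $\partial_\xi^V$ is the derivative in $V$ in the direction $\xi$.

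The terms of \eqref{eqn:4.14} that are cubic in $\xi$ and linear in $Z$ give
$(\partial^V_\xi p)(\xi,\xi)=0$. Polarizing, we see that $p(V,Z)(\xi,\xi)$ is
symmetric in $V$ and $\xi$, and that $p(V,Z)V=0$. So $\Pi D_Z$ is self-adjoint, and
$\Pi$ commutes with $D_Z$. By Proposition \ref{pro:3.1}\,(3), $\Pi$ preserves
$\mathcal S_Z$, and
\[
D^\pm(V,Z)\in\mathcal S_Z,\qquad D^\pm(V,Z)V=0,\qquad D^\pm(V,Z)J_ZV=0 .
\]
Hence the vectors $u^\pm(Z,\lambda):=D^\pm(V,Z)J_\lambda V$ are skew in
$(Z,\lambda)$.

Next take the terms of \eqref{eqn:4.14} that are quadratic in $\xi$ and linear in
$\lambda$. In the part that is linear in $Z$, the contribution of $p'$ is symmetric
in $(Z,\lambda)$. So $r=q(Z,\lambda)-q(\lambda,Z)$ satisfies
\[
\langle\partial^V_\xi r,\xi\rangle
=p(V,\lambda)(J_Z\xi,\xi)-p(V,Z)(J_\lambda\xi,\xi).
\]
Taking $\xi=V$ gives $\langle r,V\rangle=0$. Polarizing at $(V,\xi)$ then gives
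\begin{equation}\label{eqn:4.15}
q(Z,\lambda)-q(\lambda,Z)=\tfrac12u^+(Z,\lambda).
\end{equation}
The part that is independent of $Z$ reads
\[
\sum_\alpha\langle J_\alpha V,\xi\rangle\langle q(Z_\alpha,\lambda),\xi\rangle
=-\tfrac12(\partial_\lambda p')(V,0)(\xi,\xi).
\]
The right side lies in the image of $\Pi$. Pair it with $D^-(V,\lambda)$ and sum
over $\lambda=Z_\beta$. By skewness and \eqref{eqn:4.15},
\begin{equation}\label{eqn:4.16}
\sum_{\alpha,\beta}\langle u^+(Z_\alpha,Z_\beta),u^-(Z_\alpha,Z_\beta)\rangle=0 .
\end{equation}

\smallskip
\textit{Step 5: conclusion.} Let $|V|=1$, and decompose matrices with respect to
the image and the kernel of $E_V$. By \eqref{eqn:3.4}, $D$ is off-diagonal. The
expression $\langle u^\pm(Z_\alpha,Z_\beta),J_\gamma V\rangle$ is skew in
$\alpha,\beta$ and symmetric in $\beta,\gamma$, so it vanishes. Thus $D^\pm$ have no
block on the image of $E_V$. Their blocks on the kernel are $\pm B(Z)$ for some
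$B(Z)$. By \eqref{eqn:4.16},
\[
0=\sum_\alpha\langle D^+(V,Z_\alpha),D^-(V,Z_\alpha)\rangle
=-\sum_\alpha|B(Z_\alpha)|^2 .
\]
So $D^+$ is off-diagonal too, and $D^+E_V+E_VD^+=|V|^2D^+$.

Fix $Z$ with $|Z|=1$. The component of $E_V$ in $\mathcal S_Z$ is
$-\frac12J_ZD$. Taking the part of the last identity that commutes with $J_Z$, we get
\begin{equation}\label{eqn:4.17}
[D^+(V,Z),D(V,Z)]=0 .
\end{equation}
Identify $\fv$ with $\mathbb C^{a/2}$ by $J_Z$. Then $\mathcal S_Z$ consists of the
maps $\xi\mapsto B\bar\xi$ with $B$ complex symmetric. By Proposition
\ref{pro:3.1}\,(3), $D(V,Z)$ has the matrix $\phi(\bar V\bar V^T)$, where $\phi$ is a
complex linear automorphism of the symmetric matrices. The matrix of $D^+(V,Z)$ has
the form $\phi_1(\bar V\bar V^T)+\phi_2(VV^T)$ with $\phi_1,\phi_2$ complex linear.
From $D^+V=0$ we get $\phi_2(VV^T)\bar V=0$ for all $V$, so $\phi_2=0$. Thus $\Pi$
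is complex linear on $\mathcal S_Z$.

Polarizing \eqref{eqn:4.17} in $V$ and $\bar V$ now gives
$(\Pi B)\overline{B'}=B\,\overline{\Pi B'}$ for all symmetric $B,B'$. With $B'=I$
this says $\Pi B=BC$ for a fixed matrix $C$. Since $BC$ is symmetric for every
symmetric $B$, the matrix $C$ is scalar. So $\Pi$ is $0$ or $I$ on $\mathcal S_Z$.
The unit sphere of $\fz$ is connected, so $D^+\equiv0$ or $D^-\equiv0$.

Applying \eqref{eqn:4.12} to $\gamma$ or to its reverse, we obtain $(\bS,A)$ or
$(\bS,-A)$. Since $D\neq0$, exactly one of $D^\pm$ vanishes. Hence these two pairs
are not isometric.
\end{proof}

When $b$ is even, the Clifford algebra has a single irreducible module. So $\bS$
depends only on $a$ and $b$. We write $z_\pm=(\bS,\pm A)\in\mathcal U$.

\section{Proofs of the main theorems}\label{sect:5}

By Section \ref{sect:4}, if $n$ is odd and $a>0$, every orbit of the geodesic flow
on $\mathcal U$ converges to $z_+$ or to $z_-$. The next theorem shows that the
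first case is rigid.

\begin{theorem}\label{thm:5.1}
Let $n$ be odd and $a>0$. If $(M^n,\gamma'(t))\to z_+$ as $t\to\infty$, then
$(M^n,\gamma'(0))=z_+$.
\end{theorem}

\begin{proof}
Write the metric in Fermi coordinates along $\gamma$ and shift the parameter by $T$.
By Proposition \ref{pro:4.2}, the Taylor coefficients along the axis are power
series in $\varepsilon=e^{-T/N}$. Passing to the coordinates $(t,s)$ of $\bS$, we
obtain an expansion $g_\bS+\sum\varepsilon^jk_j$. The transvection by $\tau$
multiplies $k_j$ by $e^{-j\tau/N}$.

We can arrange $k_j(\partial_t,\cdot)=0$ by successive formal changes of
coordinates, each obtained by integrating in $t$. They preserve the exponential
rates and at worst introduce powers of $t$. By Lemma \ref{lem:4.3}\,(1), no such
powers survive in the $k_j$.

Let $k=k_j$ be the first nonzero term, and let $P,Q,S$ be its blocks in the frame
\eqref{eqn:3.1}. Each is a series $\sum x^{-\nu}k_\nu(s)$, in which $k_\nu$ is
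homogeneous of degree $2(\nu-j/N)$. In particular, $\nu>0$. By Lemma
\ref{lem:4.3}\,(1), the series $P$ involves only $x^{-2},x^{-3},\ldots$, and
$F:=x^{1/2}Q$ involves only $x^0,x^{-2},x^{-3},\ldots$. The $x^0$-term of $F$ is
constant in $s$. It is removed by adding to $Z$ a linear function of
$\varepsilon^jV$. We show that then $k=0$.

\smallskip
\textit{Step 1: complex lines.} Let $\dot K$ be the variation of the sectional
curvature in the direction $k$. We claim that $\dot K=0$ on the tangent planes of
complex lines, as a formal series at the plane $A\wedge Z$.

Take an analytic arc of such planes with parameter $\tau\geq0$, and suppose that
$\dot K=c\tau^l+O(\tau^{l+1})$ along it. Only finitely many terms of the coordinate
changes matter, and all derivatives of the curvature are bounded. Hence, for every
$L$,
\[
0\leq\sec+1=\varepsilon^j\bigl(c\tau^l+O(\tau^{l+1})\bigr)
+O(\varepsilon^{j+1})+O(\tau^L).
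\]
Choosing $\tau=\varepsilon^{1/(l+1)}$ and $L$ large gives $c\geq0$. On the other hand,
let $w\in\mathbb RA\oplus\fv$. The linearization of \eqref{eqn:4.10}, together with
Proposition \ref{pro:3.1}\,(1), shows that the sum of $\dot K(w\wedge e)$ is zero when
$e$ runs over an orthonormal basis of the $(-1)$-eigenspace. So every summand
vanishes along every arc, which proves the claim.

A complex line is totally geodesic, so on it $\dot K$ is the variation of the
intrinsic curvature. For the perturbation
$2\kappa_1\,dt\,dz/x+\kappa_2\,dz^2/x^2$ of $dt^2+dz^2/x^2$, this variation is
\begin{equation}\label{eqn:5.1}
\dot K=-\tfrac12(\partial_t-2)(\partial_t\kappa_2-2x\,\partial_z\kappa_1).
\end{equation}
For a conformal perturbation with factor $f$ it is
$f-\frac12x^2(\partial_x^2+\partial_z^2)f$.

\smallskip
\textit{Step 2: $S=0$ and $Q=0$.} On the lines tangent to $A\wedge Z$, formula
\eqref{eqn:5.1} gives $(\partial_t^2-2\partial_t)S(Z,Z)=0$. Hence $S=0$.

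Fix unit vectors $U\in\fv$ and $Z\in\fz$. The corresponding complex hyperbolic plane
has holomorphic coordinates $\zeta\in\operatorname{span}(U,J_ZU)$ and
$\omega=x+\frac14|\zeta|^2+\mathrm iz$. Consider the complex lines
$\zeta=\sigma\omega$ with $\sigma\in\mathbb C$ small, and their left translates. At
first order in $\sigma$ we have $\kappa_1=\re(\sigma\bar F)$ and
$\kappa_2=-2\im(\sigma\bar F)$, where $F$ stands for the component of $F(Z)$ in the
$\zeta$-plane. The operator $\partial_t-2$ is injective on the series involved. So
\eqref{eqn:5.1} gives the Cauchy--Riemann equations in $(x,z)$. Therefore
\[
L_ZF(Z)=0\quad\text{for all }Z\in\fz,\qquad L_Z:=|Z|^2\partial_x^2+\partial_Z^2 .
\]
Since $b\geq2$, we may choose orthonormal $Z_1,Z_2$. Using $Z_1$, $Z_2$ and
$Z_1\pm Z_2$, we get
\[
L_1F_1=L_2F_2=0,\qquad L_2F_1=-2\partial_1\partial_2F_2,\qquad
L_1F_2=-2\partial_1\partial_2F_1 .
\]
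A series killed by $L_1$, $L_2$ and $\partial_1\partial_2$ is killed by
$\partial_x^4$. It is therefore zero if it contains only negative powers of $x$.
This applies first to $L_2F_1$ and $L_1F_2$, and then to $F_1$. Hence $Q=0$.

\smallskip
\textit{Step 3: $P=0$.} Apply \eqref{eqn:4.8} to the expansion of the metric,
translated on the left by an arbitrary $s$. For $\varepsilon=0$, the family is
independent of $s$. By \eqref{eqn:4.13} with $p=0$, modulo trivial terms it is
$\Sigma_0$ plus $\frac14x^3D(\eta)$ in the $P$-block, up to terms of degree at least
$5$ in $\eta$. So the only contribution to \eqref{eqn:4.5} of order $\varepsilon^j$
and degree $4$ in $\eta$ is the cross term of $D$ and $P$. By \eqref{eqn:4.7}, $P$ is
orthogonal to all $D(V,Z)$. By Proposition \ref{pro:3.1}\,(3), $P$ commutes with
every $J_Z$.

Thus, at second order in $\sigma$, the restriction of $k$ to the line
$\zeta=\sigma\omega$ is conformal with factor $|\sigma|^2xP(U,U)$. Put
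$\mathcal D=\partial_x^2-2x^{-2}$. Step 1 gives
$(\mathcal D+\partial_Z^2)(xP)=0$ for every unit vector $Z$. Hence
$\partial_1\partial_2(xP)=0$ and $\mathcal D^2(xP)=0$. Since
\[
\mathcal D^2x^{1-\nu}=(\nu-2)(\nu+1)\nu(\nu+3)\,x^{-3-\nu},
\]
we conclude that $P=x^{-2}p(s)$.

It remains to use the linearized Einstein equation. Its
$\partial_t\partial_t$-component gives $\tr p=0$. In the frame \eqref{eqn:3.1}, each
derivative in $s$ carries a positive power of $x$. So the coefficient of $x^{-2}$ in
the $\fv$-block can be computed as if $p$ were constant. The Ricci endomorphism of a
level set of $t$ is then $-\frac b2(I+P)^{-2}$ on $\fv$, and its variation is $bP$.
The shape operator $H=\frac12g_t^{-1}\partial_tg_t$ has trace $-(\frac a2+b)$ and
variation $-P$. Hence $\partial_tH+(\tr H)H$ has variation $(2+\frac a2+b)P$. The
Ricci endomorphism of the ambient metric is the difference of these two operators,
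so $(2+\frac a2)P=0$. This proves $k=0$.

\smallskip
By induction on $j$, the expansion is trivial to all orders. So each
$O(n)$-invariant polynomial in the tensors $\nabla^jR$ takes the same value at
$\gamma(T)$ as on $\bS$, up to an error that is $O(\varepsilon^L)$ for every $L$. This
value is a convergent power series in $\varepsilon$ and is analytic in $T$, so the two
values are equal. Invariant polynomials separate the orbits of $O(n)$. Hence $M^n$ is
isometric to $\bS$. Finally, Proposition \ref{pro:3.1}\,(4) and $z_+\neq z_-$ give
$\gamma'=A$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:1.1}}\label{sect:5.1}~

If $M^n$ is compact, Theorem A shows that it is a sphere, because the other compact
simply connected rank one symmetric spaces have even dimension. Assume that $M^n$ is
noncompact and not flat, and normalize it as in Proposition \ref{pro:4.1}. If $a=0$,
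then $\sec\geq-1$ and \eqref{eqn:4.10} give $M^n=\mathbb H^n$. So let $a>0$, and
denote the geodesic flow on $\mathcal U$ by $\varphi_t$.

Choose a closed neighborhood $\mathcal N$ of $z_-$ that does not contain $z_+$. Take it
so small that, on $\mathcal N$, the operator $R_w$ has $b$ eigenvalues below $-\frac34$
and $a$ eigenvalues above $-\frac12$. We claim that some open neighborhood
$\mathcal N'$ of $z_-$ satisfies $\varphi_t(\mathcal N')\subset\mathcal N$ for all
$t\geq0$.

Otherwise there are points tending to $z_-$ whose orbits leave $\mathcal N$. Their
first exit times tend to infinity, because $z_-$ is fixed. A limit $z$ of the exit
points lies on $\partial\mathcal N$, and $\varphi_t(z)\in\mathcal N$ for all $t\leq0$.
By Propositions \ref{pro:4.2} and \ref{pro:4.3}, $\varphi_t(z)\to z_-$ as
$t\to-\infty$. The reversed orbit therefore converges to $z_+$. Theorem \ref{thm:5.1}
gives $z=z_-$, which contradicts $z\in\partial\mathcal N$. This proves the claim.

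Suppose that $M^n$ is not isometric to $\bS$, and fix $o\in M^n$. By Theorem
\ref{thm:5.1}, the orbit of every unit vector at $o$ converges to $z_-$, and so it enters
$\mathcal N'$. The unit sphere at $o$ is compact. Hence there is an $r>0$ such that all
outer unit normals $w$ of the geodesic sphere of radius $r$ about $o$ lie in
$\mathcal N$. The spectral projections of $R_w$ then split the tangent bundle of
$\mathbb S^{n-1}$ into subbundles of ranks $a$ and $b$. Both ranks lie strictly between
$0$ and $n-1$, so both Euler classes vanish. This contradicts
$\chi(\mathbb S^{n-1})=2$. Hence $M^n$ is the Damek--Ricci space $\bS$.\qed

\subsection{Completion of the proof of Theorem \ref{thm:1.2}}\label{sect:5.2}~

By Theorem \ref{thm:1.1}, each of the two manifolds has constant curvature or is
homothetic to a Damek--Ricci space. The density determines the Einstein constant, and
this settles the cases in which that constant is nonnegative. If it is negative, the
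first zero of $\theta$ on the positive imaginary axis determines the scale. The order of
that zero determines $b$, and hence $a=n-1-b$. If $a=0$, both manifolds are real
hyperbolic. If $a>0$, then $b$ is even, and the Clifford module $\fv$ is determined by
its dimension. So the two Damek--Ricci spaces are isometric.\qed

\begin{thebibliography}{99}

\bibitem{BTV95}
Berndt, J., Tricerri, F., Vanhecke, L.:
Generalized Heisenberg Groups and Damek--Ricci Harmonic Spaces.
Lecture Notes in Math., vol. 1598. Springer, Berlin (1995)

\bibitem{Bes78}
Besse, A.L.:
Manifolds all of whose Geodesics are Closed.
Springer, Berlin (1978)

\bibitem{BCG95}
Besson, G., Courtois, G., Gallot, S.:
Entropies et rigidit\'es des espaces localement sym\'etriques de courbure
strictement n\'egative.
Geom. Funct. Anal. \textbf{5}, 731--799 (1995)

\bibitem{DR92}
Damek, E., Ricci, F.:
A class of nonsymmetric harmonic Riemannian spaces.
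Bull. Amer. Math. Soc. (N.S.) \textbf{27}, 139--142 (1992)

\bibitem{Heb06}
Heber, J.:
On harmonic and asymptotically harmonic homogeneous spaces.
Geom. Funct. Anal. \textbf{16}, 869--890 (2006)

\bibitem{IS18}
Itoh, M., Satoh, H.:
Harmonic Hadamard manifolds and Gauss hypergeometric differential equations.
arXiv:1808.00625

\bibitem{Kni12}
Knieper, G.:
New results on noncompact harmonic manifolds.
Comment. Math. Helv. \textbf{87}, 669--703 (2012)

\bibitem{LS91}
Lempert, L., Sz\H oke, R.:
Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex
structures on the tangent bundle of Riemannian manifolds.
Math. Ann. \textbf{290}, 689--712 (1991)

\bibitem{LX26}
Luo, Y., Xing, C.:
Legendrian submanifolds in the unit sphere with conformal Maslov form and constant
sectional curvature.
arXiv preprint (2026)

\bibitem{Mok12}
Mok, N.:
Extension of germs of holomorphic isometries up to normalizing constants with
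respect to the Bergman metric.
J. Eur. Math. Soc. \textbf{14}, 1617--1656 (2012)

\bibitem{Nik05}
Nikolayevsky, Y.:
Two theorems on harmonic manifolds.
Comment. Math. Helv. \textbf{80}, 29--50 (2005)

\bibitem{RR96}
Ramachandran, K., Ranjan, A.:
Harmonic manifolds with some specific volume densities.
arXiv:dg-ga/9603013

\bibitem{RS03}
Ranjan, A., Shah, H.:
Busemann functions in a harmonic manifold.
Geom. Dedicata \textbf{101}, 167--183 (2003)

\bibitem{Sza90}
Szab\'o, Z.I.:
The Lichnerowicz conjecture on harmonic manifolds.
J. Differential Geom. \textbf{31}, 1--28 (1990)

\end{thebibliography}
\end{document}
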